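\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[totalwidth=16cm,totalheight=23cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hpq}{\mathbb H^{p,q}}
\newcommand{\Hh}{\widehat{\mathbb H}^{p,q}}
\newcommand{\Lh}{\widehat\Lambda}
\newcommand{\dr}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Maximal submanifolds and the Anosov subgroups of $SL(4,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every torsion-free Anosov subgroup of $SL(4,\R)$ is isomorphic to a convex cocompact Kleinian group. This completes a classification begun by Canary and Tsouvkas. The argument goes through maximal submanifolds of the pseudo-hyperbolic space $\HH^{p,q}$. We show that any group of isometries which preserves a properly convex domain of $\HH^{p,q}$ also preserves a complete maximal submanifold of dimension $p$, whatever the topology of its limit set. If the group is convex cocompact and torsion-free, the quotient can be taken to be the interior of a compact aspherical $p$-manifold. As a further application, we determine all the $\HH^{p,q}$-convex cocompact groups with critical exponent $p-1$.
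\end{abstract}

\maketitle

\section{Introduction}

\subsection{Anosov subgroups of $SL(4,\R)$}

Let $\Gamma$ be a finitely generated group, with word length $|\cdot|_\Gamma$. A representation $\rho$ of $\Gamma$ in $SL(d,\R)$ or $PGL(d,\R)$ is \emph{$P_k$-Anosov} if, for some $c>0$, the singular values $\sigma_1\geq\cdots\geq\sigma_d$ satisfy
\[
\frac{\sigma_k}{\sigma_{k+1}}(\rho(\gamma))\geq c\,e^{c|\gamma|_\Gamma}\qquad\text{for all }\gamma\in\Gamma~.
\]
It is \emph{Anosov} if this holds for some $k$; the conditions for $k$ and $d-k$ are equivalent. The notion is due to Labourie \cite{La} and Guichard--Wienhard \cite{GW}, and this form of the definition comes from \cite{KLP,BPS}. It implies that $\Gamma$ is word hyperbolic, and that $\rho$ has finite kernel and discrete image.

A basic problem is to find which groups occur in a given dimension. Canary and Tsouvkas \cite{CT} proved that a torsion-free Anosov subgroup of $SL(3,\R)$ is a free group or a surface group. They also proved that a torsion-free $P_1$-Anosov subgroup of $SL(4,\R)$ is isomorphic to a convex cocompact subgroup of $PO(3,1)=\mathrm{Isom}(\HH^3)$. Their work leaves one case open in dimension $4$.

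\begin{question}\label{q:main}
Which torsion-free groups have a $P_2$-Anosov representation in $SL(4,\R)$? Are they all isomorphic to convex cocompact subgroups of $PO(3,1)$?
\end{question}

Some cases follow from earlier work. When the Gromov boundary $\dr\Gamma$ is a $2$-sphere, a positive answer is obtained by combining \cite{DGK1,DGK2,SST} with geometrization. In general the boundary of a one-ended example is planar, and hyperbolic groups with planar boundary are conjectured to be virtually Kleinian. That conjecture contains those of Cannon and of Kapovich--Kleiner \cite{KK}, and it is known under extra assumptions such as the existence of a cubulation, see \cite{Ha}. Even in full generality it would only answer Question \ref{q:main} up to finite index, since some torsion-free hyperbolic groups with planar boundary are not Kleinian \cite{KK}.

\subsection{Kleinian groups}

Our first result answers Question \ref{q:main}.

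\begin{theorem}\label{tm:sl4}
A torsion-free group which has an Anosov representation in $SL(4,\R)$ is isomorphic to a convex cocompact subgroup of $PO(3,1)$.
\end{theorem}

Conversely, convex cocompact subgroups of $SO_0(3,1)\subset SL(4,\R)$ are Anosov. Up to finite index, the Anosov subgroups of $SL(4,\R)$ and the convex cocompact Kleinian groups are therefore the same abstract groups. The proof is completed in Section \ref{sc:proof}.

\subsection{The pseudo-hyperbolic space}

To prove Theorem \ref{tm:sl4} one has to produce a $3$-manifold. We find it as a maximal submanifold of a pseudo-hyperbolic space.

Throughout the paper $p\geq2$ and $q\geq1$. The space $\Hpq$ is the set of negative lines in $\R^{p,q+1}$. It has signature $(p,q)$, curvature $-1$ and isometry group $PO(p,q+1)$, and its boundary $\dr_\infty\Hpq$ is the set of isotropic lines. For $q=1$ it is the anti-de Sitter space. A \emph{maximal submanifold} will always be a connected, space-like submanifold of dimension $p$ with zero mean curvature.

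We follow an idea of Bonsante and Schlenker \cite{BS}. To extend a homeomorphism of the circle to the disk, they view its graph as a curve in $\dr_\infty\HH^{2,1}$ and fill it by a maximal surface. They control this surface by comparing two dual convex sets, the convex hull and the domain of dependence of the curve, by means of a time-like width which is at most $\pi/2$. Their existence theorem, which holds in $\HH^{p,1}$, was extended to $\HH^{2,q}$ in \cite{CTT,LTW}. Seppi, Smith and Toulisse \cite{SST} then proved existence and uniqueness in all signatures. In all these results the data at infinity is a sphere of dimension $p-1$. Here no sphere is given, and we use the width to construct one.

\subsection{Anosov groups and convex cocompactness}

An infinite $P_1$-Anosov subgroup of $PO(p,q+1)$ has a limit set $\Lambda\subset\dr_\infty\Hpq$, homeomorphic to its Gromov boundary.

\begin{defi}\label{df:cc}
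The set $\Lambda$ is \emph{negative} if one can choose a non-zero vector on each of its lines so that any two of these vectors have negative scalar product. An infinite subgroup of $PO(p,q+1)$ is \emph{$\Hpq$-convex cocompact} if it is $P_1$-Anosov and its limit set is negative.
\end{defi}

Danciger, Gu\'eritaud and Kassel introduced these groups through cocompact actions on convex sets, and proved the equivalence with this definition \cite{DGK1,DGK2}. The link with Question \ref{q:main} is given by two known facts.

\begin{prop}\label{pr:bridge}
\begin{enumerate}
\item If $\rho:\Gamma\to SL(4,\R)$ is $P_2$-Anosov, then $\wedge^2\rho$ is a $P_1$-Anosov representation in $PO(3,3)$.
\item \textup{(\cite[Proposition 1.10]{DGK1})} If the limit set of a $P_1$-Anosov subgroup of $PO(p,q+1)$ is connected, then it is negative either for the scalar product of $\R^{p,q+1}$ or for its opposite.
\end{enumerate}
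\end{prop}

The space relevant to Theorem \ref{tm:sl4} is thus $\HH^{3,2}$.

\subsection{Existence of invariant maximal submanifolds}

The main tool is an existence theorem which holds in every signature, and for groups which need not be discrete. A \emph{properly convex domain} is a non-empty open subset of projective space which is convex and bounded in some affine chart.

\begin{theorem}\label{tm:existence}
Let $G$ be a subgroup of $PO(p,q+1)$. If $G$ preserves a properly convex domain contained in $\Hpq$, then it preserves a complete maximal submanifold of $\Hpq$. The converse holds when $G$ is irreducible.
\end{theorem}

For convex cocompact groups with boundary a $(p-1)$-sphere, the invariant submanifold is obtained in \cite{SST}. When the limit set is smaller, it is the graph of a $1$-Lipschitz map from a closed subset of $S^{p-1}$ to $S^q$, and the problem is to extend this map so that its graph remains invariant. For $q=1$, and a group preserving the time orientation, one can take the largest extension, as in \cite{ABBZ}. For $q\geq2$ there is no largest extension, and those given by Kirszbraun's theorem have no reason to be invariant.

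\begin{cor}\label{cr:action}
A discrete subgroup of $PO(p,q+1)$ which preserves a properly convex domain of $\Hpq$ acts smoothly and properly discontinuously on $\R^p$. So does an irreducible Coxeter group whose Gram matrix is non-degenerate of signature $(p,q+1)$.
\end{cor}

The domain itself has dimension $p+q$; the content of the corollary is that $q$ plays no role. Both statements are proved in Section \ref{sc:existence}.

\subsection{The behavior at infinity}

For convex cocompact groups, the quotient can be compactified in the same way as a convex cocompact hyperbolic manifold.

\begin{theorem}\label{tm:ball}
Let $\Gamma$ be $\Hpq$-convex cocompact, with limit set $\Lambda$. There is a $\Gamma$-invariant complete maximal submanifold $M$ with the following properties.
\begin{enumerate}
\item Its closure $\overline M$ is a closed $p$-ball whose boundary contains $\Lambda$.
\item The action of $\Gamma$ on $\overline M\setminus\Lambda$ is properly discontinuous and cocompact.
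\end{enumerate}
If $\Gamma$ is torsion-free, $(\overline M\setminus\Lambda)/\Gamma$ is a compact aspherical $p$-manifold with fundamental group $\Gamma$.
\end{theorem}

Here and below, compact manifolds are topological manifolds, possibly with boundary. The theorem is proved in Section \ref{sc:cc}, and it has two consequences.

\begin{theorem}\label{tm:po}
Every torsion-free $P_1$-Anosov subgroup of $PO(p,q+1)$ is the fundamental group of a compact aspherical manifold of dimension $\max(p,q+1)$.
\end{theorem}

\begin{theorem}\label{tm:3q}
Let $\Gamma$ be torsion-free and $\HH^{3,q}$-convex cocompact, with $q$ arbitrary. The action of $\Gamma$ on $\overline M$ is topologically conjugate to the action of a convex cocompact subgroup of $PO(3,1)$ on $\overline{\HH^3}$.
\end{theorem}

Closed hyperbolic manifolds show that the dimension in Theorem \ref{tm:po} cannot be lowered. Theorem \ref{tm:3q} has no analog for $p\geq4$, since there are $\HH^{p,1}$-convex cocompact groups with boundary $S^{p-1}$ which are not lattices \cite{LM,MST}. For other work on the topology of these groups, see \cite{BK,Li}.

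\subsection{The critical exponent}

The critical exponent of an $\Hpq$-convex cocompact group is
\[
\delta(\Gamma)=\limsup_{R\to\infty}\frac1R\log\#\{\gamma\in\Gamma~|~\log\|\gamma\|\leq R\}~.
\]
Glorieux and Monclair \cite{GM} proved that $\delta(\Gamma)\leq p-1$, and asked about the case of equality. For groups of closed $p$-manifolds this was settled in \cite{GM,CTT} when $p=2$, and by Mazzoli and Viaggi \cite{MV} in general. With Theorem \ref{tm:ball} no assumption on the group is needed.

\begin{theorem}\label{tm:exponent}
Let $\Gamma$ be $\Hpq$-convex cocompact. Then $\delta(\Gamma)<p-1$, unless $\Gamma$ acts cocompactly on a totally geodesic copy of $\HH^p$.
\end{theorem}

\subsection{Convex sets of width $\pi/2$}

Two points $x,y$ at time-like distance $t$ satisfy $\la x,y\ra=-\cos t$. So the bound $\pi/2$ on the width takes, in any signature, the form $\la x,y\ra\leq0$. For a convex set, this inequality means that the set is contained in its dual. We show that an invariant convex set with this property can be enlarged, invariantly, as long as some room is left between it and its dual. A set which cannot be enlarged is therefore self-dual. We then show that a self-dual convex set meets the boundary at infinity along a whole $(p-1)$-sphere, to which the theorem of \cite{SST} applies.

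These two steps have classical relatives. For a Euclidean scalar product, Barker and Foran \cite{BF} enlarged cones to self-dual ones, and Rogers \cite{Ro} completed sets to bodies of constant width with the same symmetries. In our case the group is not compact, and a uniform estimate is required (Lemma \ref{lm:room}). The second step is a version for cones of Minty's theorem on monotone operators \cite{Mi}; see \cite{Sv,RS} for the role of convex duality in that theory and in Kirszbraun's theorem.

\subsection{What follows}

Section \ref{sc:background} fixes notations and states the results that we quote on maximal graphs and on Anosov groups. Section \ref{sc:cones} deals with convex cones, with no group present. The invariant maximal graphs are constructed in Section \ref{sc:existence}, and Section \ref{sc:cc} describes them near the limit set of a convex cocompact group. The topological consequences are drawn in Section \ref{sc:proof}. Appendix \ref{sc:exponent} proves Theorem \ref{tm:exponent} by the maximum principle.

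\section{The pseudo-hyperbolic space}\label{sc:background}

The material of this section is known. We recall it in the form used later, for readers who come to the subject from discrete groups.

\subsection{Definitions}

Let $V=\R^p\times\R^{q+1}$, with the scalar product
\[
\la(u,v),(u',v')\ra=u\cdot u'-v\cdot v'~.
\]
We write $x\cdot y$ and $|x|$ for the Euclidean product and norm of $V$, and $\|g\|$ for the operator norm. With $J(u,v)=(u,-v)$ we have $\la x,y\ra=x\cdot Jy$. It follows that $|\la x,y\ra|\leq|x||y|$. For $g\in O(V)=O(p,q+1)$ we have $g^{-1}=Jg^TJ$, so that $\|g^{-1}\|=\|g\|$.

We work in the double cover of $\Hpq$, which is the quadric
\[
\Hh=\{x\in V~|~\la x,x\ra=-1\}~.
\]
It embeds in the sphere of rays of $V$, and its boundary there is the set $\dr_\infty\Hh$ of isotropic rays. The ray through $y\neq0$ is denoted by $[y]$.

\subsection{Space-like graphs}

Let $S^p_+$ be the open upper hemisphere of $S^p$. The map
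\begin{equation}\label{eq:chart}
[(u,v)]\longmapsto\left(\frac{\big(u,\sqrt{|v|^2-|u|^2}\big)}{|v|},\frac{v}{|v|}\right)
\end{equation}
is a homeomorphism from $\Hh\cup\dr_\infty\Hh$ to $\overline{S^p_+}\times S^q$. It identifies $\dr_\infty\Hh$ with $S^{p-1}\times S^q$, and the metric of $\Hh$ is conformal to $g_{S^p}-g_{S^q}$.

A \emph{space-like graph} is the graph of a smooth map $S^p_+\to S^q$ whose differential has norm less than $1$ at each point. Such a map extends to a $1$-Lipschitz map on $\overline{S^p_+}$. A space-like graph $M$ is therefore diffeomorphic to $\R^p$, and its closure $\overline M=M\cup\dr_\infty M$ is a closed ball. Every complete, connected, space-like $p$-submanifold of $\Hpq$ has two lifts $\pm M$ to $\Hh$, and they are space-like graphs \cite[Section 3]{SST}.

\begin{lemma}\label{lm:graph}
Let $M\subset\Hh$ be a space-like graph.
\begin{enumerate}
\item If $x,y\in M$, then $\la x,y\ra\leq-1$.
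\item If $x\in M$ and $[y]\in\dr_\infty M$, then $\la x,y\ra<0$.
\item A discrete subgroup of $O(V)$ which preserves $M$ acts properly discontinuously on it.
\end{enumerate}
\end{lemma}

\begin{proof}
Two points $(w,z),(w',z')$ of the graph of a $1$-Lipschitz map satisfy $w\cdot w'\leq z\cdot z'$. By (\ref{eq:chart}), this means that
\[
\la x,y\ra\leq-\sqrt{\la x,x\ra\la y,y\ra}\qquad\text{for }[x],[y]\in\overline M~.
\]
This gives (1), and the weak inequality in (2). If $\la x,y\ra=0$ in (2), then $x$ is a maximum of $\la\cdot,y\ra$ on $M$, so $y$ is orthogonal to $T_xM$. This is impossible, because $y$ is isotropic and the orthogonal of $T_xM$ in $V$ is negative definite.

For (3), note that $x\mapsto T_xM$ is a continuous equivariant map to the space $O(V)/(O(p)\times O(q+1))$ of positive definite $p$-planes, on which $O(V)$ acts properly.
\end{proof}

\subsection{Maximal graphs with given boundary}

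\begin{defi}
An \emph{admissible sphere} is a subset of $\dr_\infty\Hh$ which is the graph of a $1$-Lipschitz map $S^{p-1}\to S^q$ and contains no pair of opposite rays.
\end{defi}

These are the lifts of the ``non-negative spheres'' of \cite{SST}. The next statement is Theorem A of that paper, written in the double cover (see \cite[Sections 3 and 4]{SST}).

\begin{theorem}[Seppi--Smith--Toulisse]\label{tm:sst}
For every admissible sphere $\Sigma$ there is a unique complete maximal submanifold $M\subset\Hh$ with $\dr_\infty M=\Sigma$. It is a space-like graph.
\end{theorem}

By uniqueness, an element of $O(V)$ which preserves $\Sigma$ preserves $M$. Moreover $\overline M$ contains no pair of opposite rays, so it embeds in projective space.

\subsection{Limit sets of Anosov groups}\label{ssc:anosov}

We first justify point (1) of Proposition \ref{pr:bridge}. The wedge product is a form of signature $(3,3)$ on $\wedge^2\R^4$, preserved by $SL(4,\R)$. The two largest singular values of $\wedge^2g$ are $\sigma_1\sigma_2$ and $\sigma_1\sigma_3$, and their ratio is $\sigma_2/\sigma_3$.

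Now let $\Gamma\subset PO(p,q+1)$ be infinite and $P_1$-Anosov. There is a continuous equivariant map $\xi:\dr\Gamma\to\dr_\infty\Hpq$, with image the limit set $\Lambda$, which has the following properties \cite{GW,GGKW,BPS}.
\begin{itemize}
\item[(A1)] If $a\neq b$, the lines $\xi(a)$ and $\xi(b)$ are not orthogonal.
\item[(A2)] Suppose that $\gamma_n\to a$ and $\gamma_n^{-1}\to b$ in $\Gamma\cup\dr\Gamma$, with $a,b\in\dr\Gamma$. Then $\gamma_n$ converges in $\mathbb P(\mathrm{End}\,V)$ to the map of rank one with image $\xi(a)$ and kernel $\xi(b)^\perp$.
\end{itemize}
Fix a Cayley graph of $\Gamma$. Let $E$ be the set of pairs of endpoints of the bi-infinite geodesics through the identity. It is a compact set of pairs of distinct points of $\dr\Gamma$, and we have:
\begin{itemize}
\item[(A3)] For every $a\in\dr\Gamma$ there are a sequence $(\gamma_n)$ and a pair $(a',b)\in E$ such that $\gamma_n^{-1}\to a$, $\gamma_n\to b$ and $\gamma_na\to a'$.
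\end{itemize}
Indeed, let $\gamma_n^{-1}$ run along a geodesic ray from the identity to $a$. A subsequence of the images of this ray by $\gamma_n$ converges to a bi-infinite geodesic through the identity.

Suppose moreover that $\Lambda$ is negative, and let $\Lh$ be a set of vectors as in Definition \ref{df:cc}, normalized by $|\lambda|=1$. Given $\lambda_0\in\Lh$, each of the other vectors is determined by the sign of its product with $\lambda_0$, and depends continuously on its line. Since $\Lambda$ has at least two points, it follows that $\Lh$ is unique up to a global sign, and that $\Lh\to\Lambda$ is a homeomorphism. Each element of $\Gamma$ thus has exactly one lift to $O(V)$ preserving $\R_{>0}\Lh$, and we identify $\Gamma$ with the group of these lifts.

By (A2), any sequence of distinct elements of $\Gamma$ has a subsequence such that
\begin{equation}\label{eq:rank1}
\frac{\gamma_n}{\|\gamma_n\|}\longrightarrow t\,\la\,\cdot\,,\lambda^-\ra\,\lambda^+~,\qquad t\neq0~.
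\end{equation}
Here $\lambda^+,\lambda^-\in\Lh$ correspond to the limits of $\gamma_n$ and of $\gamma_n^{-1}$ in $\dr\Gamma$.

\section{Convex cones in $\R^{p,q+1}$}\label{sc:cones}

\subsection{Definitions}

By a \emph{cone} we mean a closed convex cone of $V$. It is \emph{solid} if its interior is not empty. The dual of a cone $C$ is
\[
C^*=\{y\in V~|~\la x,y\ra\leq0\text{ for all }x\in C\}~.
\]
As usual $C^{**}=C$, and $C$ is solid if and only if $C^*$ contains no line.

\begin{defi}
A subset $A\subset V$ is \emph{non-positive} if $\la x,y\ra\leq0$ for all $x,y\in A$. A cone $C$ is \emph{self-dual} if $C=C^*$.
\end{defi}

The cone generated by a non-positive set is non-positive, and a cone $C$ is non-positive exactly when $C\subset C^*$. The model is the cone over the convex hull of an admissible sphere in anti-de Sitter space. Its dual is the cone over the closure of the domain of dependence; compare \cite[Section 4.3]{BS}.

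We denote by $B(x,r)$ the closed Euclidean ball of center $x$ and radius $r$.

\begin{lemma}\label{lm:ball}
If $B(x,r)\subset C^*$, then $-\la x,z\ra\geq r|z|$ for all $z\in C$.
\end{lemma}

\begin{proof}
For $z\neq0$ the vector $x+rJz/|z|$ is in $C^*$, and its product with $z$ is $\la x,z\ra+r|z|$.
\end{proof}

\subsection{From convex domains to non-positive cones}

The cone over a properly convex domain of $\Hpq$ need not be non-positive, but it contains a canonical cone which is.

\begin{lemma}\label{lm:domain}
Let $K$ be a solid cone containing no line, with $\la x,x\ra\leq0$ for all $x\in K$. Then $K\cap K^*$ is solid and non-positive.
\end{lemma}

\begin{proof}
Non-positivity follows from the definition of $K^*$. Both $K$ and $K^*$ are solid. Suppose that their interiors are disjoint. By the Hahn--Banach theorem there is $y\neq0$ such that $\la y,\cdot\ra$ is non-negative on $K$ and non-positive on $K^*$.

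The second condition says that $y\in K$, and the first then forces $\la y,y\ra=0$. For $x\in K$ and $t>0$ we get
\[
0\geq\la y+tx,y+tx\ra=2t\la x,y\ra+t^2\la x,x\ra~.
\]
Dividing by $t$ and letting $t\to0$ gives $\la x,y\ra\leq0$. So $\la y,\cdot\ra$ vanishes on the solid cone $K$, a contradiction.
\end{proof}

\subsection{The boundary at infinity of a self-dual cone}

We denote by $\dr_\infty C$ the set of isotropic rays contained in a cone $C$.

\begin{prop}\label{pr:sphere}
If $C$ is a solid self-dual cone, then $\dr_\infty C$ is an admissible sphere.
\end{prop}

\begin{proof}
Let $u\in S^{p-1}$. We first find $v\in S^q$ such that $(u,v)\in C$. Set $z=(2u,0)$, and let $a$ be the point of $C$ closest to $z$ for the Euclidean distance. Since $C$ is a convex cone,
\[
(z-a)\cdot a=0\qquad\text{and}\qquad(z-a)\cdot x\leq0\quad\text{for all }x\in C~.
\]
Let $a'=J(z-a)$. These two relations say that $\la a,a'\ra=0$ and that $a'\in C^*=C$.

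Write $a=(u_1,v)$, so that $a'=(2u-u_1,v)$. As $C$ is non-positive,
\[
4|u_1-u|^2=\la a-a',a-a'\ra=\la a,a\ra+\la a',a'\ra\leq0~.
\]
Hence $a=a'=(u,v)$ and $\la a,a\ra=0$, that is, $|v|=1$.

If $(u,v)$ and $(u',v')$ are two points of $C\cap(S^{p-1}\times S^q)$, then $u\cdot u'\leq v\cdot v'$. So $v$ is determined by $u$, and it is a $1$-Lipschitz function of $u$. Finally $C$ is the dual of a solid cone, so it contains no pair of opposite rays.
\end{proof}

\section{The existence of invariant maximal graphs}\label{sc:existence}

In this section $G$ is any subgroup of $O(V)$. Note that the dual of a $G$-invariant cone is $G$-invariant.

\subsection{Thickening an orbit}

Under a perturbation of a vector $x$, the product $\la x,gx\ra$ varies by an amount of the order of $\|g\|$, which is unbounded. To keep an orbit non-positive we therefore need a margin of the same order.

\begin{lemma}\label{lm:thicken}
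Let $X\subset V$ be compact. Suppose that there is $c>0$ such that
\[
-\la x,gx'\ra\geq c\|g\|\qquad\text{for all }x,x'\in X,~g\in G~.
\]
Let $X_\epsilon$ be the closed $\epsilon$-neighborhood of $X$. Then $GX_\epsilon$ is non-positive for all small enough $\epsilon>0$.
\end{lemma}

\begin{proof}
Let $R=\max_{x\in X}|x|$. For $y,y'\in X_\epsilon$ and $g\in G$ we have
\[
\la y,gy'\ra\leq(-c+2R\epsilon+\epsilon^2)\|g\|~,
\]
which is negative if $\epsilon$ is small. The lemma follows, since $\la g_1y,g_2y'\ra=\la y,g_1^{-1}g_2y'\ra$.
\end{proof}

The main point is that this margin exists at every point of an invariant cone which is interior to the dual cone.

\begin{lemma}\label{lm:room}
Let $C$ be a solid $G$-invariant cone, and let $x\in C\cap\mathrm{int}(C^*)$. There is $c>0$ such that $-\la x,gx\ra\geq c\|g\|$ for all $g\in G$.
\end{lemma}

\begin{proof}
Choose balls $B(x,r)\subset C^*$ and $B(x_0,r_0)\subset C$, with $r,r_0>0$ and $x_0\neq0$. Since $gx\in C$, Lemma \ref{lm:ball} gives
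\[
-\la x,gx\ra\geq r|gx|~.
\]
It remains to bound $\|g\|$ by a multiple of $|gx|$. Let $|e|=1$. The vectors $z_\pm=g(x\pm re)$ belong to $C^*$. Lemma \ref{lm:ball}, applied to the cone $C^*$, shows that $r_0|z_\pm|\leq-\la x_0,z_\pm\ra$. Adding these two inequalities, we obtain
\[
2r|ge|\leq|z_+|+|z_-|\leq-\frac2{r_0}\la x_0,gx\ra\leq\frac{2|x_0|}{r_0}|gx|~.
\]
The statement holds with $c=r^2r_0/|x_0|$.
\end{proof}

\subsection{Invariant self-dual cones}

\begin{prop}\label{pr:selfdual}
Every solid, non-positive, $G$-invariant cone $C_0$ is contained in a $G$-invariant self-dual cone.
\end{prop}

\begin{proof}
Order by inclusion the non-positive $G$-invariant cones which contain $C_0$. The closure of the union of a chain is again such a cone. By Zorn's lemma there is a maximal one, which we call $C$. It is solid and $C\subset C^*$.

Suppose that $C\neq C^*$. The interior of $C^*$ is connected, and it meets $C$. It is not contained in $C$, because $C$ is closed and $C^*$ is the closure of its interior. So it contains a point $x\in\dr C$.

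By Lemmas \ref{lm:room} and \ref{lm:thicken}, there is $\epsilon>0$ such that the set $A=G\,B(x,\epsilon)$ is non-positive. We can take $\epsilon$ so small that $B(x,\epsilon)\subset C^*$, and then $A\subset C^*$. Thus $A\cup C$ is non-positive and $G$-invariant, and so is the cone that it generates. This cone contains $x$ in its interior, so it is strictly larger than $C$. This contradicts the maximality of $C$.
\end{proof}

\begin{theorem}\label{tm:linear}
Let $C_0$ be a solid, non-positive, $G$-invariant cone. There are a $G$-invariant self-dual cone $C\supset C_0$ and a $G$-invariant complete maximal submanifold $M\subset\Hh$ such that $\dr_\infty M=\dr_\infty C$.
\end{theorem}

\begin{proof}
Take $C$ as in Proposition \ref{pr:selfdual}. By Proposition \ref{pr:sphere}, $\dr_\infty C$ is a $G$-invariant admissible sphere. Theorem \ref{tm:sst} provides $M$, and its uniqueness part shows that $M$ is invariant.
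\end{proof}

\subsection{Groups preserving a convex domain}

\begin{proof}[Proof of Theorem \ref{tm:existence}]
Let $\Omega\subset\Hpq$ be an invariant properly convex domain, and let $K$ be one of the two opposite cones over $\overline\Omega$. Each element of the group has exactly one lift to $O(V)$ which preserves $K$. These lifts form a group which preserves $K\cap K^*$. By Lemma \ref{lm:domain} we can apply Theorem \ref{tm:linear}, and we project the resulting submanifold to $\Hpq$.

Conversely, suppose that an irreducible group preserves a complete maximal submanifold. It lifts to a subgroup of $O(V)$ preserving a space-like graph $M$. The cone generated by $M$ is non-positive by Lemma \ref{lm:graph}. It spans $V$ by irreducibility, so it is solid. Being contained in its dual, it contains no line, and Lemma \ref{lm:ball} shows that its interior consists of negative vectors. This interior projects to an invariant properly convex domain of $\Hpq$.
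\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:action}]
The first statement follows from Theorem \ref{tm:existence} and Lemma \ref{lm:graph} (3).

For the second, let $W$ be the Coxeter group. Its geometric representation identifies it with a discrete subgroup of $O(V)$, generated by the reflections $s_i$ in a basis of simple roots $\alpha_i$ \cite[Chapters 5 and 6]{Hu}. By the Perron--Frobenius theorem, the smallest eigenvalue of the Gram matrix, which is negative, has an eigenvector with positive entries. So the open set
\[
U=\Big\{x=\sum x_i\alpha_i~\Big|~x_i>0\text{ and }\la x,\alpha_i\ra<0\text{ for all }i\Big\}
\]
is not empty.

If $ws_i$ is longer than $w$, then $w\alpha_i$ has non-negative coordinates, and $ws_ix=wx-2\la x,\alpha_i\ra w\alpha_i$. By induction on the length, $wx$ has positive coordinates for all $w\in W$ and $x\in U$. Hence $\la wx,y\ra<0$ for $x,y\in U$. The set $WU$ thus generates a solid, non-positive, invariant cone, and we conclude by Theorem \ref{tm:linear} and Lemma \ref{lm:graph} (3).
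\end{proof}

\begin{remark}
Theorem \ref{tm:existence} fails for convex sets with empty interior. The stabilizer $O(p,q)$ of a point would act on an invariant space-like graph with compact stabilizers, hence with orbits of dimension at least $pq$. This is impossible for $q\geq2$.
\end{remark}

\section{Maximal graphs of convex cocompact groups}\label{sc:cc}

We now fix an $\Hpq$-convex cocompact group $\Gamma$, lifted to $O(V)$ as in Section \ref{ssc:anosov}. We consider $\xi$ as a map to $\Lh$, and use $\Lambda$ also for the set of rays through $\Lh$.

An invariant sphere could contain light-like segments issuing from $\Lambda$, and the action would then not be controlled by (\ref{eq:rank1}). We first choose the initial cone so as to exclude such segments, and then study the action on the closed ball.

\subsection{The choice of a cone}

Consider the compact set
\[
X=\{\xi(a)+\xi(b)~|~(a,b)\in E\}~.
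\]

\begin{lemma}\label{lm:initial}
For small enough $\epsilon>0$, the set $\Gamma X_\epsilon\cup\Lh$ generates a solid, non-positive, $\Gamma$-invariant cone.
\end{lemma}

\begin{proof}
A vector of $X$ is the sum of two distinct elements of $\Lh$, so
\begin{equation}\label{eq:X}
\la x,\lambda\ra<0\qquad\text{for all }x\in X,~\lambda\in\Lh~.
\end{equation}
By compactness the same inequality holds for $x\in X_\epsilon$ if $\epsilon$ is small. It then holds for $x\in\Gamma X_\epsilon$, because $\Gamma$ preserves $\R_{>0}\Lh$. So we only have to check the hypothesis of Lemma \ref{lm:thicken}.

For $x,x'\in X$ and $\gamma\in\Gamma$, the vector $\gamma x'$ is a positive combination of two elements of $\Lh$. By (\ref{eq:X}), the ratio $-\la x,\gamma x'\ra/\|\gamma\|$ is positive. Suppose that it tends to $0$ along a sequence $(x_n,x_n',\gamma_n)$. Since $X$ is compact, we can assume that $x_n\to x$, that $x_n'\to x'$ and that the $\gamma_n$ are distinct. By (\ref{eq:rank1}), a subsequence of the ratios tends to $-t\la x',\lambda^-\ra\la x,\lambda^+\ra$. This number is not zero by (\ref{eq:X}), a contradiction.
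\end{proof}

We apply Theorem \ref{tm:linear} to this cone. It gives an invariant self-dual cone $C\supset X_\epsilon\cup\Lh$, and an invariant complete maximal submanifold $M$ whose boundary $\Sigma=\dr_\infty C$ contains $\Lambda$.

\subsection{Absence of light-like segments at the limit set}

\begin{lemma}\label{lm:transverse}
Let $\lambda\in\Lh$.
\begin{enumerate}
\item There is a sequence $(\gamma_n)$ in $\Gamma$ such that $|\gamma_n\lambda|\to0$.
\item If $y\in C$ and $\la y,\lambda\ra=0$, then $y$ is a non-negative multiple of $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\lambda=\xi(a)$, and take $(\gamma_n)$ and $(a',b)\in E$ as in (A3). Set $\alpha=\xi(a')$ and $\beta=\xi(b)$, and fix $\mu\in\Lh\setminus\{\lambda\}$. After extracting a subsequence, (\ref{eq:rank1}) and the equality $\|\gamma_n^{-1}\|=\|\gamma_n\|$ give
\begin{equation}\label{eq:two}
\frac{\gamma_n}{\|\gamma_n\|}\to t\la\,\cdot\,,\lambda\ra\beta~,\qquad
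\frac{\gamma_n^{-1}}{\|\gamma_n\|}\to t'\la\,\cdot\,,\beta\ra\lambda~,
\end{equation}
with $t,t'\neq0$. As $\la\mu,\lambda\ra\neq0$, there is $c>0$ such that $|\gamma_n\mu|\geq c\|\gamma_n\|$ for all $n$. In particular $|\gamma_n\mu|\to\infty$. We also have, in $\Lh$,
\[
\alpha_n:=\frac{\gamma_n\lambda}{|\gamma_n\lambda|}\to\alpha~,\qquad
\beta_n:=\frac{\gamma_n\mu}{|\gamma_n\mu|}\to\beta~.
\]
Now $\la\lambda,\mu\ra=|\gamma_n\lambda||\gamma_n\mu|\la\alpha_n,\beta_n\ra$, and $\la\alpha,\beta\ra\neq0$. This proves (1).

Let $y$ be as in (2). Since $\alpha+\beta\in X$, the ball $B(\alpha_n+\beta_n,\epsilon/2)$ lies in $C=C^*$ for large $n$. The vector $\gamma_ny$ belongs to $C$ and is orthogonal to $\alpha_n$. Lemma \ref{lm:ball} therefore gives
\[
\frac\epsilon2|\gamma_ny|\leq-\la\alpha_n+\beta_n,\gamma_ny\ra
=-\frac{\la\mu,y\ra}{|\gamma_n\mu|}\leq\frac{|y|}{c\|\gamma_n\|}~.
\]
So the vectors $y_n=\|\gamma_n\|\gamma_ny$ are bounded. But $y=\gamma_n^{-1}y_n/\|\gamma_n\|$, and the second limit in (\ref{eq:two}) shows that $y\in\R\lambda$. The coefficient is non-negative because $C$ contains no line.
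\end{proof}

\begin{cor}\label{cr:transverse}
Let $L$ be a compact subset of $\overline M\setminus\Lambda$. There is $c>0$ such that $-\la y,\lambda\ra\geq c|y|$ for all $[y]\in L$ and $\lambda\in\Lh$.
\end{cor}

\begin{proof}
By compactness it is enough to know that $\la y,\lambda\ra<0$. This is Lemma \ref{lm:graph} (2) if $[y]\in M$, and it follows from Lemma \ref{lm:transverse} (2) if $[y]\in\Sigma\setminus\Lambda$.
\end{proof}

\subsection{The action on the closed ball}

\begin{lemma}\label{lm:convergence}
Let $L\subset\overline M\setminus\Lambda$ be compact, let $[y_n]\in L$ with $|y_n|=1$, and suppose that $\gamma_n\to a\in\dr\Gamma$. Then $|\gamma_ny_n|\to\infty$ and $[\gamma_ny_n]\to[\xi(a)]$.
\end{lemma}

\begin{proof}
It suffices to show that every subsequence has a further subsequence with these properties. So we can assume that $y_n\to y$ and that (\ref{eq:rank1}) holds, with $\lambda^+=\xi(a)$. Then $\gamma_ny_n/\|\gamma_n\|$ tends to $t\la y,\lambda^-\ra\lambda^+$, which is not zero by Corollary \ref{cr:transverse}. Hence $|\gamma_ny_n|\to\infty$, and $[\gamma_ny_n]$ tends to $[\lambda^+]$ or to $[-\lambda^+]$. The limit lies in $\overline M$, which does not contain $[-\lambda^+]$.
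\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:ball}]
Since $\overline M$ embeds equivariantly in projective space, we can keep working with rays. Point (1) holds by construction. By Lemma \ref{lm:convergence}, a compact subset of $\overline M\setminus\Lambda$ meets only finitely many of its translates, so the action is properly discontinuous.

For cocompactness, consider the compact set
\begin{equation}\label{eq:D}
D=\{[y]\in\overline M~|~|\gamma y|\geq|y|\text{ for all }\gamma\in\Gamma\}~.
\end{equation}
It is disjoint from $\Lambda$ by Lemma \ref{lm:transverse} (1). If $[y]\in\overline M\setminus\Lambda$, Lemma \ref{lm:convergence} shows that the function $\gamma\mapsto|\gamma y|$ is proper. It has a minimum at some $\gamma_0$, and $[\gamma_0y]\in D$. This proves (2).

Finally $\overline M\setminus\Lambda$ is a closed ball with a closed subset of its boundary removed, so it is a contractible $p$-manifold with boundary $\Sigma\setminus\Lambda$. If $\Gamma$ is torsion-free, the action is free, and the last assertion follows.
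\end{proof}

\section{Proof of the main results}\label{sc:proof}

\subsection{Groups with disconnected boundary}

The limit set of a $P_1$-Anosov group need not be negative for either sign of the scalar product. We deal with this by splitting the group as a free product.

\begin{proof}[Proof of Theorem \ref{tm:po}]
Let $n=\max(p,q+1)$. We can assume that the group $\Gamma$ is not trivial. By the theorems of Grushko and Stallings,
\[
\Gamma=\Gamma_1*\cdots*\Gamma_k~,
\]
where each $\Gamma_i$ is infinite cyclic or one-ended. Each factor is a retract of $\Gamma$, so it is undistorted, hence $P_1$-Anosov. By (A2) its limit set is $\Lambda_i=\xi(\dr\Gamma_i)$.

If $\Gamma_i$ is cyclic, set $N_i=S^1\times[0,1]$. If $\Gamma_i$ is one-ended, then $\Lambda_i$ is connected. By Proposition \ref{pr:bridge} (2), $\Gamma_i$ is then convex cocompact in $\Hpq$ or, after changing the sign of the scalar product, in $\HH^{q+1,p-1}$. Theorem \ref{tm:ball} gives a compact aspherical manifold $N_i$ of dimension $p$ or $q+1$, with fundamental group $\Gamma_i$.

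We claim that if $N_i$ is closed, then $k=1$. Choose the sign of the scalar product for which $\Lambda_i$ is negative. Since $N_i$ has no boundary, the rays through $\Lh_i$ form a whole admissible sphere, the graph of a map $f$. If $k\geq2$, there is a point in $\dr\Gamma\setminus\dr\Gamma_i$, and its image by $\xi$ is spanned by a vector $\mu=(u,v)$ with $|u|=|v|=1$. By (A1), the function $\la\mu,\cdot\ra$ does not vanish on the connected set $\Lh_i$. Replacing $\mu$ by $-\mu$ if necessary, we can assume that it is negative there. However
\[
\la\mu,(u,f(u))\ra=1-v\cdot f(u)\geq0~.
\]
This contradiction proves the claim.

Multiply each $N_i$ by a closed ball, so that it has dimension $n$. If $k=1$ we are done. Otherwise all the $N_i$ have non-empty boundary, and we take their boundary connected sum. It is homotopy equivalent to their wedge, so it is aspherical with fundamental group $\Gamma$.
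\end{proof}

\subsection{Theorems \ref{tm:sl4} and \ref{tm:3q}}

We use the following standard consequence of the work of Thurston \cite{Th,Ka} and Perelman \cite{MT}.

\begin{theorem}[Hyperbolization]\label{tm:hyp}
Let $N$ be a compact aspherical $3$-manifold whose fundamental group is infinite and word hyperbolic. Then $N$ is homeomorphic to $(\overline{\HH^3}\setminus\Lambda')/\Gamma'$, where $\Gamma'\subset PO(3,1)$ is torsion-free and convex cocompact, with limit set $\Lambda'$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{tm:sl4}]
We can assume that the group $\Gamma$ is not trivial. If the representation $\rho$ is $P_1$-Anosov, or equivalently $P_3$-Anosov, the result is due to Canary and Tsouvkas \cite{CT}.

Otherwise $\rho$ is $P_2$-Anosov. By Proposition \ref{pr:bridge} (1), $\wedge^2\rho$ is a $P_1$-Anosov representation in $PO(3,3)$. Its kernel is finite, hence trivial. Theorem \ref{tm:po}, with $p=3$ and $q=2$, shows that $\Gamma$ is the fundamental group of a compact aspherical $3$-manifold. Since $\Gamma$ is word hyperbolic, Theorem \ref{tm:hyp} applies.
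\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:3q}]
We apply Theorem \ref{tm:hyp} to $(\overline M\setminus\Lambda)/\Gamma$ and lift the homeomorphism to the universal covers. This gives an isomorphism of $\Gamma$ with $\Gamma'$, and an equivariant homeomorphism $F:\overline M\setminus\Lambda\to\overline{\HH^3}\setminus\Lambda'$. Let $\xi':\dr\Gamma\to\Lambda'$ be the equivariant homeomorphism, and extend $F$ to $\Lambda$ by $\xi'\circ\xi^{-1}$.

Let $z_n\in\overline M\setminus\Lambda$ converge to $[\xi(a)]$. Write $z_n=\gamma_nd_n$, with $d_n$ in the compact set $D$ of (\ref{eq:D}). The sequence $(\gamma_n)$ leaves every finite set, and by Lemma \ref{lm:convergence} its only accumulation point is $a$. Since $F(D)$ is a compact subset of $\overline{\HH^3}\setminus\Lambda'$, it follows that $F(z_n)=\gamma_nF(d_n)\to\xi'(a)$. So the extension is a continuous equivariant bijection between compact spaces, hence a conjugacy.
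\end{proof}

\appendix

\section{The critical exponent}\label{sc:exponent}

We prove Theorem \ref{tm:exponent} by adapting to $M$ Sullivan's construction of eigenfunctions from conformal measures \cite{Su}. We keep the notations of Section \ref{sc:cc}, and set $\delta=\delta(\Gamma)$.

Patterson's construction (see \cite{GM}, or \cite{CZZ} for a general version) gives a probability measure $m$ on $\Lh$ which is conformal of dimension $\delta$. This means that
\begin{equation}\label{eq:PS}
\int F(\gamma\lambda)\,dm(\lambda)=\int F(\lambda)\,dm(\lambda)
\end{equation}
for every $\gamma\in\Gamma$ and every continuous function $F$ on $\R_{>0}\Lh$ which is homogeneous of degree $-\delta$.

For $\lambda\in\Lh$, let $h_\lambda=-\la\cdot,\lambda\ra$. This function is positive on $M$ by Lemma \ref{lm:graph}. Let $\lambda^N$ be the component of $\lambda$ normal to $M$ in $\Hh$, and set $n_\lambda=-\la\lambda^N,\lambda^N\ra\geq0$.

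\begin{lemma}\label{lm:laplace}
On $M$ we have
\[
\Delta h_\lambda^{-\delta}=\delta(\delta+1-p)\,h_\lambda^{-\delta}+\delta(\delta+1)\,n_\lambda h_\lambda^{-\delta-2}~.
\]
\end{lemma}

\begin{proof}
Since $M$ is maximal, the position vector satisfies $\Delta x=px$, so $\Delta h_\lambda=ph_\lambda$. At $x\in M$ we have the orthogonal decomposition
\[
\lambda=-\nabla h_\lambda+\lambda^N+h_\lambda x~.
\]
As $\lambda$ is isotropic, $\la\nabla h_\lambda,\nabla h_\lambda\ra=h_\lambda^2+n_\lambda$. The formula follows from the chain rule.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:exponent}]
Suppose that $\delta\geq p-1$. Then $\delta>0$, so $\Gamma$ is not elementary and acts minimally on $\Lambda$. The support of $m$ is therefore all of $\Lh$. Consider the function
\[
\phi=\int h_\lambda^{-\delta}\,dm(\lambda)
\]
on $M$. It is smooth and positive, it is $\Gamma$-invariant by (\ref{eq:PS}), and it is subharmonic by Lemma \ref{lm:laplace}.

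Every orbit in $M$ meets the set $D$ of (\ref{eq:D}). By Corollary \ref{cr:transverse} there is $c>0$ such that
\begin{equation}\label{eq:decay}
\phi(x)\leq(c|x|)^{-\delta}\qquad\text{for }x\in M\text{ with }[x]\in D~.
\end{equation}
Since $M$ is closed in $V$, the function $\phi$ attains its maximum. By the strong maximum principle it is constant.

It then follows from (\ref{eq:decay}) that $M\cap D$ is bounded in $V$, so $\Gamma$ acts cocompactly on $M$. By Lemma \ref{lm:convergence}, this implies that $\Sigma=\Lambda$.

Moreover $\Delta\phi=0$, so Lemma \ref{lm:laplace} gives $\delta=p-1$ and $n_\lambda=0$ for all $\lambda\in\Lh$. Fix $x\in M$. Then $\Lh$ lies in $\R x\oplus T_xM$, and has negative product with $x$. So $\Sigma$ is contained in the boundary of the totally geodesic copy $P$ of $\HH^p$ tangent to $M$ at $x$. Both $\Sigma$ and $\dr_\infty P$ are graphs over $S^{p-1}$, hence they are equal. By the uniqueness in Theorem \ref{tm:sst}, $M=P$.
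\end{proof}

\end{document}
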